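# Dilute Quantum Droplets from the Many-Body Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bosons with a negative scattering length $a$ and a three-body repulsion are expected, on meanfield grounds, to form dilute self-bound droplets. I prove this from the three-dimensional $N$-body Schrödinger equation, for a class of finite-range two- and three-body forces which need not be weak and are not scaled with $N$. As $a\to0^-$ the exact energy per particle is given, uniformly in $N$, by the cubic–quintic functional, whose three-body coupling is the full scattering hypervolume $D$. The first bound state appears at a sharp particle number proportional to $\sqrt D/a^2$. Finite droplets have the meanfield profile, and arbitrarily large ones saturate at the density $6\pi|a|/D$.

PACS numbers: 03.75.Hh, 05.30.Jp

Self-bound droplets have now been observed in dipolar gases and in Bose mixtures [1], where quantum fluctuations prevent the collapse [2]. An earlier mechanism, proposed by Bulgac [3], needs only one species and short-range forces. It leaves open whether such a droplet is the ground state of any many-body Hamiltonian. In units $\hbar^2/2m=1$ the proposal rests on the functional

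$$
\mathcal E[\phi]=\int d^3x\left(|\nabla\phi|^2+\frac{g_2}{2}\phi^4+\frac{g_3}{6}\phi^6\right),\qquad g_2=8\pi a<0,\quad g_3=2D>0. \tag{1}
$$

The equilibrium density $\rho_0$ and the energy per particle $\mu_0$ of infinite matter can be read from the identity

$$
\frac{g_2}{2}\rho^2+\frac{g_3}{6}\rho^3=\mu_0\rho+\frac{g_3}{6}\rho(\rho-\rho_0)^2,\qquad \rho_0=-\frac{3g_2}{2g_3},\quad \mu_0=-\frac{3g_2^2}{8g_3}. \tag{2}
$$

Let $E_{\rm MF}(N)$ be the infimum of $\mathcal E$ at $\int\phi^2=N$. The following facts are known [4]. The ratio $E_{\rm MF}(N)/N$ is continuous and nonincreasing. It vanishes for $N\le N_c$ and is negative for $N>N_c$, where

$$
N_c=M_c\,\frac{\sqrt D}{(8\pi a)^2} \tag{3}
$$

and $M_c>0$ is a pure number [5]. For $N>N_c$ every minimizing sequence has a subsequence which, after translations, converges in $H^1$. In addition, Eq. (2) and a flat trial profile show that $E_{\rm MF}(N)/N\mu_0\to1$ when $N/N_c\to\infty$.

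In Ref. [3] the coupling $g_3$ comes from an Efimov resonance. Zwerger [6] argued that Eq. (1) also applies near a zero of the scattering length, with $D$ the hypervolume of Tan [7], and predicted that $N$ bosons first bind at $|a|\propto N^{-1/2}$. This picture was developed in Refs. [8], where the effective functional is again the starting point. The rigorous results concern mostly other regimes. The dilute energy is known for repulsive two-body forces [9], repulsive three-body forces [10], and both together [11]. A limited attraction is allowed in Refs. [12], but with $a>0$. For pair forces with $a<0$ Seiringer [13] proved that some cluster is bound. The cubic–quintic functional has been derived in one and two dimensions in a meanfield scaling of the potentials [14]. Very recently Triay and Visconti [15] obtained stability bounds for attractive three-dimensional gases with a three-body repulsion, also with $N$-dependent potentials. To my knowledge the binding energy, threshold and density of a three-dimensional droplet have not been derived for unscaled forces. That is the purpose of this Letter.

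Consider $N$ bosons in free space, with the Hamiltonian

$$
H_\lambda=-\sum_i\Delta_i+\sum_{i<j}(V-\lambda v)(x_i-x_j)+\sum_\tau W_\tau , \tag{4}
$$

where $\tau$ runs over all triples. The potentials $V$ and $v\ge0$ are bounded and radial, and they vanish for $r\ge1$. The three-body potential $W$ is bounded, symmetric, translation invariant and of finite range. Only $\lambda>0$ will be varied.

I assume that $V$ has zero scattering length, in the sense that $2\Delta f=Vf$ has a regular radial solution with $0<f\le1$ and $f=1$ for $r\ge1$. For a repulsive core followed by an attractive well the condition $f\le1$ is automatic, since $r^2f'$ first rises and then falls to zero. I normalize $v$ by $\int f^2v=1$. If $f_\lambda\simeq1-a/r$ is the zero-energy solution for $V-\lambda v$, Green's identity gives

$$
g_2=8\pi a=-\lambda\int vff_\lambda=-\lambda+O(\lambda^2). \tag{5}
$$

Call a pair *close* if its separation is less than 1, and a triple *linked* if it contains at least two close pairs. Let $t_\tau$ be the indicator that $\tau$ is linked, and let $\mathbf b_{ij}=(\nabla\ln f)(x_i-x_j)$. The second and last assumption is that, for some $\delta>0$,

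$$
U_{123}\equiv W_{123}-2\left(\mathbf b_{12}\cdot\mathbf b_{13}+\mathbf b_{21}\cdot\mathbf b_{23}+\mathbf b_{31}\cdot\mathbf b_{32}\right)\ \ge\ \delta\,t_{123}. \tag{6}
$$

Examples are easy to give. Take any smooth $f$ of the above form, put $V=2\Delta f/f$, and take any admissible $W\ge(\delta+6\max|\mathbf b|^2)\,t$.

With $F=\prod_{i<j}f(x_i-x_j)$, direct differentiation gives $H_0F=F\sum_\tau U_\tau$, as is familiar for Jastrow functions [16]. Hence, for real $\Psi=F\Phi$,

$$
Q\equiv\langle\Psi|H_0|\Psi\rangle=\int F^2\Big(\sum_i|\nabla_i\Phi|^2+\sum_\tau U_\tau\Phi^2\Big). \tag{7}
$$

At $a=0$ the pair force has thus been traded exactly for a weight and a three-body force, both of finite range. The three-body coupling is defined by

$$
g_3=\inf_h\int d^3x_2\,d^3x_3\;f_{12}^2f_{13}^2f_{23}^2\Big(\sum_{i=1}^3|\nabla_ih|^2+U_{123}h^2\Big), \tag{8}
$$

where $h$ is translation invariant and equals 1 on all sufficiently large triangles. Equation (6) and Hardy's inequality for $1-h$ show that $g_3>0$. This is the variational form of Tan's hypervolume [17], and it contains $V$ and $W$ to all orders.

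Let $E(N)$ be the bottom of the spectrum of $H_\lambda$. By placing groups of particles far apart one sees that $E(N)$ is nonpositive and subadditive. The main result is

$$
\lim_{\lambda\to0^+}\ \sup_{N\ge1}\ \frac{|E(N)-E_{\rm MF}(N)|}{N|\mu_0|}=0. \tag{9}
$$

In particular $N$ may be sent to infinity first, and infinite matter has the energy $\mu_0[1+o(1)]$ per particle. The onset of binding is sharp. For every $\kappa>0$ and all sufficiently small $\lambda$,

$$
E(N)=0\ \text{ if }\ N\le(1-\kappa)N_c,\qquad E(N)<0\ \text{ if }\ N\ge(1+\kappa)N_c. \tag{10}
$$

Since the center of a droplet is delocalized, its shape has to be described through the density seen in a single measurement of all the positions,

$$
\rho(x)=\sum_iJ(x-x_i),\qquad J(x)\propto e^{-\sqrt{1+x^2/R^2}},\quad\int J=1,\quad R=\lambda^{-0.61}. \tag{11}
$$

The resolution $R$ lies between the interparticle distance, of order $\lambda^{-1/3}$, and the surface thickness, of order $\lambda^{-1}$. Let $\lambda\to0$, take any normalized states with energy $E(N)+o(N|\mu_0|)$, and denote by $\langle\cdot\rangle$ the average with $|\Psi|^2$. If $N/N_c\to\gamma\in(1,\infty)$, then

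$$
\Big\langle\inf_\phi\int|\rho-\phi^2|\Big\rangle=o(N), \tag{12}
$$

where $\phi$ runs over the minimizers of $\mathcal E$ with $\int\phi^2=\gamma N_c$, translates included. If $N/N_c\to\infty$, however fast, then for every $\kappa>0$

$$
\Big\langle\int_{|\rho-\rho_0|>\kappa\rho_0}\rho\Big\rangle=o(N). \tag{13}
$$

Almost all the particles are then found at the density $\rho_0=6\pi|a|/D$.

I first prove the lower bound on the energy, in five steps. Replacing $\Psi$ by $|\Psi|$ does not raise the energy, so $\Psi$ is taken real and normalized. A small $\varepsilon>0$ is fixed. Constants $C$ depend only on $V$, $v$ and $W$. The symbol $o(1)$ refers to $\lambda\to0$ at fixed $\varepsilon$, uniformly in $N$ and $\Psi$. The numbers of close pairs and of linked triples are denoted by $P$ and $T$.

I shall repeatedly divide space into cubes, specify which particles lie in which cube, and freeze all but a few of them. The remaining ones move in their own cube, with no boundary condition. If $B$ is a cube of side $s$ and $\eta$ has zero mean on $B^n$, the Poincaré, Hardy and Sobolev inequalities read [18]

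$$
\int\eta^2\le s^2\!\int|\nabla\eta|^2,\qquad \int\frac{\eta^2}{|x_1-x_2|^2}\le C\!\int|\nabla\eta|^2\ \ (n\ge2),\qquad \|\eta\|_6^2\le C\!\int|\nabla\eta|^2\ \ (n=1). \tag{14}
$$

The first step removes a defect of the weight $F$, which becomes arbitrarily small when many particles meet. Let $d_{ij}$ be the distance from the set $\{x_i,x_j\}$ to the nearest other particle. Let $\zeta(d)$ be 0 for $d\le1/2$, 1 for $d\ge1$, and linear in between. Define

$$
\ln\tilde F=\sum_{i<j}\zeta(d_{ij})\ln f(x_i-x_j). \tag{15}
$$

If a pair contributes to this sum, each of its members has at most one other particle within the distance $1/2$. A ball of radius 2 therefore contains at most $C$ contributing pairs. It follows that inserting, removing or moving one particle changes $\ln\tilde F$ by at most $C$, and that $|\nabla_k\ln\tilde F|\le C$.

If particle $k$ belongs to no linked triple, then $\nabla_k\ln\tilde F=\nabla_k\ln F$ almost everywhere. Otherwise these vectors differ by at most $C(1+m_k)$, where $m_k$ is the number of particles close to $k$. Since $\sum_km_k(m_k-1)\le6T$, one obtains $\sum_k|\nabla_k\ln(F/\tilde F)|^2\le CT$. Now $\tilde F\nabla(\Psi/\tilde F)=F\nabla\Phi+\Psi\nabla\ln(F/\tilde F)$, so Eqs. (6) and (7) imply

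$$
\sum_i\int\tilde F^2\,|\nabla_i(\Psi/\tilde F)|^2+\langle T\rangle\le CQ. \tag{16}
$$

When at most three particles move, the weight in this formula is within fixed factors of a constant.

The second step is a rough bound on the cost of high densities. For three particles in a cube $B$ of side $s\ge1/4$, and any function $\chi$,

$$
\int_{B^3}\chi^2\le Cs^6\int_{B^3}\left(|\nabla\chi|^2+t\chi^2\right). \tag{17}
$$

To see this write $\chi=c+\eta$, with $c$ the mean of $\chi$. One has $\int t\ge s^3/C$ and $t\le4/|x_1-x_2|^2$. Hardy's inequality then gives $c^2s^3\le C\int(t\chi^2+|\nabla\chi|^2)$, and Poincaré's inequality bounds $\int\eta^2$.

Take now any grid of cubes of side $s\ge1$, with occupation numbers $n_B$. A cube with $n\ge3$ particles is divided into $k^3$ equal subcubes, where $k=\lfloor(n/3)^{1/3}\rfloor$, so that $k^3\ge n/24$. One can form at least $(n-2k^3)/3\ge n/9$ disjoint triples, each inside one subcube. If $s/k\ge1/4$, Eq. (17) shows that together they contribute at least $n(k/s)^6/C\ge n^3/Cs^6$ to the left side of Eq. (16). If $s/k<1/4$, then $n>192s^3$. In this case divide the cube instead into $\lceil2s\rceil^3\le27s^3$ parts. All triples within one part are linked, and convexity gives at least $n^3/Cs^6$ linked triples. Summing over the cubes,

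$$
s^{-6}\Big\langle\sum_B(n_B-2)_+^3\Big\rangle\le CQ. \tag{18}
$$

Call $B$ *$n_0$-crowded* if $B$ and its 26 neighbors together hold more than $n_0\ge108$ particles. If $n'$ is the largest of these 27 occupation numbers, then $n_B\le n'\le C(n'-2)^3/n_0^2$. Hence

$$
\langle\text{number of particles in $n_0$-crowded cubes}\rangle\le Cs^6n_0^{-2}\,Q. \tag{19}
$$

The field that will enter the meanfield functional is built from the measured density (11), and it depends on the configuration:

$$
\psi=(\sqrt\rho-\sqrt{\rho_-})_+,\qquad u=\min(\psi,\sqrt{\rho_+}),\qquad\rho_-=\varepsilon^5\lambda,\quad\rho_+=\lambda/\varepsilon. \tag{20}
$$

Note that $u^2\le\psi^2\le(\rho-\rho_-)_+$, so that $\int u^2\le N$. On a grid of side $\ell=2\rho_-^{-1/3}$ let $\sigma$ be the step function equal to $(n_B-2)_+/\ell^3$ in $B$. Since $|\nabla J|\le J/R$ and $\ell/R\to0$, the kernel $J$ varies by a factor $1+o(1)$ over one cube. Using $2/\ell^3=\rho_-/4$ one finds

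$$
\psi^2\le(\rho-\rho_-/2)_+\le[1+o(1)]\,J*\sigma. \tag{21}
$$

Jensen's inequality and Eq. (18) then give

$$
\Big\langle\int\psi^6\Big\rangle+\rho_-^3\,\big\langle{\rm vol}\{\rho>\rho_-\}\big\rangle\le CQ. \tag{22}
$$

It is convenient to introduce

$$
\mathcal K=\Big\langle\int|\nabla u|^2+\frac{g_3}{6}u^6\Big\rangle,\qquad\mathcal A=\frac{|g_2|}{2}\Big\langle\int u^4\Big\rangle,\qquad Z=\varepsilon\min\{\lambda^2N,\ (\lambda^2N)^{2/3}Q\}. \tag{23}
$$

The third step bounds the attraction with the correct constant:

$$
\lambda\Big\langle\sum_{i<j}v_{ij}\Big\rangle\le(1+C\varepsilon)\mathcal A+C\varepsilon Q+CZ. \tag{24}
$$

Close pairs which belong to linked triples contribute at most $C\lambda\langle T\rangle=o(1)Q$. Call the other close pairs isolated. They contribute $\frac\lambda2\langle\sum_iy_i\rangle$, where $y_i=v(x_i-x_j)$ if $i$ forms an isolated pair with some $j$, and $y_i=0$ otherwise.

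Use a grid of side $L=\lambda^{-0.62}$, and let $B^+$ be the cube $B$ enlarged by 1 on every side. Let particle $i$ move in $B$ and freeze the others, $n$ of which lie in $B^+$. By Eq. (19) the cases with $n>n_1=\lambda^{-1.4}$ contribute in total at most $C\lambda L^6n_1^{-2}Q=C\lambda^{0.08}Q$. Suppose then that $n\le n_1$.

Let $w(x_i)$ be the ratio of the values of $\tilde F^2$ with and without particle $i$. It lies between $1/C$ and $C$. It equals 1 if no particle is close to $i$, and it equals $f^2(x_i-x_j)$ if $(i,j)$ is isolated. Therefore $\int_Bwy_i\le n$ and $\int_Bw^{-1}\le L^3+Cn=L^3[1+o(1)]$.

Write $\chi=\Psi/\tilde F=c+\eta$, with $c$ the mean over $x_i\in B$. The Schwarz inequality gives $c^2L^6\le\int_Bw\chi^2\int_Bw^{-1}$. The function $y_i$ is bounded and is supported in a volume at most $Cn$. Using $\chi^2\le(1+\varepsilon)c^2+(1+1/\varepsilon)\eta^2$, and the Hölder and Sobolev inequalities for the last term, one obtains

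$$
\int_Bwy_i\chi^2\le(1+2\varepsilon)\frac n{L^3}\int_Bw\chi^2+\frac C\varepsilon\,n_1^{2/3}\int_Bw|\nabla_i\chi|^2. \tag{25}
$$

For $x\in B$ let $\nu_i(x)$ be the number of particles other than $i$ in $B^+$, divided by $L^3$. Since $\lambda n_1^{2/3}\to0$, Eqs. (16) and (25) give

$$
\lambda\Big\langle\sum_{i<j}v_{ij}\Big\rangle\le(1+2\varepsilon)\frac\lambda2\Big\langle\sum_i\nu_i(x_i)\Big\rangle+o(1)Q. \tag{26}
$$

The terms with $\nu_i\le\varepsilon^3\lambda$ can be estimated in two ways. Their contribution is clearly at most $\varepsilon^3\lambda^2N$. On the other hand $\int\nu_i\le8N$, so the potential $\lambda\nu_i\mathbf 1(\nu_i\le\varepsilon^3\lambda)$ has $L^{3/2}$ norm at most $4\varepsilon(\lambda^2N)^{2/3}$. The Sobolev inequality in the whole space, applied to $x_i$, and Eq. (16) bound the same contribution by $C\varepsilon(\lambda^2N)^{2/3}Q$. It is therefore at most $CZ$.

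The remaining part of $\sum_i\nu_i(x_i)$ is at most $\sum_B(n_B^+)^2/L^3$. Here $n_B^+$ is the number of particles in $B^+$, and only cubes with $n_B^+>\varepsilon^3\lambda L^3$ are included. Let $B'$ be the concentric cube of side $(1+\varepsilon)L$. Since $R/L\to0$,

$$
(1-\varepsilon)n_B^+\le\int_{B'}\rho\le(1+\varepsilon)\int_{B'}\psi^2+(1+1/\varepsilon)\rho_-|B'| .
$$

The last term is at most $C\varepsilon n_B^+$. By the Schwarz inequality $(n_B^+)^2/L^3\le(1+C\varepsilon)\int_{B'}\psi^4$. The field $\psi$ does not depend on the grid, and on averaging over translations of the grid $\sum_B\int_{B'}$ becomes $(1+\varepsilon)^3\int$. Finally $\lambda\psi^4\le\lambda u^4+\varepsilon\psi^6$, and Eqs. (5) and (22) complete the proof of Eq. (24). The same argument applies when $v$ is a multiple of the indicator of the unit ball, and it gives

$$
\lambda\langle P\rangle\le C(\mathcal A+Q+Z). \tag{27}
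$$

The fourth step extracts the exact coupling $g_3$. Let $B$ be a cube of side $\ell$ which is not $n_2$-crowded, with $n_2=\varepsilon^{-7}$. Let its $n$ particles move and freeze the others. Let $w$ now be the product of those factors of $F^2$ which involve a moving particle, so that $(\min f)^{n_2^2}\le w\le1$. With a bar denoting the mean over $B^n$, I claim that for every $\chi$

$$
\overline{w\Big(|\nabla\chi|^2+\sum_{\tau\subset B}U_\tau\chi^2\Big)}\ \ge\ [1-o(1)]\binom n3\frac{g_3}{\ell^6}\ \overline{w\chi^2}. \tag{28}
$$

This is a few-body statement, since $n$ stays bounded while $\ell\to\infty$. One may assume that $n\ge3$, that $\overline{w\chi^2}=1$, and that the left side is at most $n_2^3g_3\ell^{-6}$. Write again $\chi=c+\eta$. Then $\overline{|\nabla\eta|^2}=O(\ell^{-6})$ and $\overline{\eta^2}=O(\ell^{-4})$, whence $c^2\ge1-o(1)$.

For a triple $\tau$ of diameter $d$, let $\theta$ be 1 for $d\le\ell^{1/4}$, 0 for $d\ge\ell^{1/2}$, and linear in $\ln d$ in between. Let $\Omega_\tau\subset B^n$ be defined by three conditions. The diameter satisfies $d\le\sqrt\ell$. The center of mass $z$ of $\tau$ is farther than $4\sqrt\ell$ from the boundary of $B$ and from the other $n-3$ particles. None of these $n-3$ particles belongs to a close pair.

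In $\Omega_\tau$ the weight $w$ is exactly the weight of Eq. (8). Fix $z$ and the other particles, and use $h=1+\theta\eta/c$ as a trial function of the six relative coordinates. One has $c\nabla h=\theta\nabla\chi+\eta\nabla\theta$, and $ch=\chi$ on the support of $U_\tau$. The kinetic energy of the relative motion does not exceed the total one. Thus, with $\alpha=1/\ln\ell$,

$$
c^2g_3\le\int_{d\le\sqrt\ell}w\Big[(1+\alpha)\sum_{i\in\tau}|\nabla_i\chi|^2+U_\tau\chi^2+(1+\alpha^{-1})\eta^2|\nabla\theta|^2\Big]. \tag{29}
$$

Integrate over the allowed positions of $z$ and of the other particles, whose volume is $[1-o(1)]\ell^{3n-6}$, and divide by $\ell^{3n}$. Since $|\nabla\theta|\le C/(d\ln\ell)$, Hardy's inequality bounds the last term by $O(\ell^{-6}/\ln\ell)$. If two different triples share a particle, their sets $\Omega_\tau$ are disjoint. In the sum over $\tau$ no kinetic energy is therefore used twice, and Eq. (28) follows.

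The fifth step recovers the gradient term. It may seem that Eq. (28) has used all the kinetic energy. However, one can first divide the wave function by a collective factor which is almost constant in each small cube. Let $\Lambda$ be the $C^1$ function which vanishes for $\rho\le\rho_-$ and has $\Lambda''=1/(2\rho)$ for $\rho>\rho_-$. Put

$$
S(x_1,\dots,x_N)=\int\Lambda(\rho(x))\,d^3x,\qquad\Psi=Fe^S\chi .
$$

An integration by parts in Eq. (7) gives

$$
Q=Q_S-\Big\langle\sum_i\left(\Delta_iS+|\nabla_iS|^2+2\nabla_i\ln F\cdot\nabla_iS\right)\Big\rangle,\qquad Q_S=\int F^2e^{2S}\Big(|\nabla\chi|^2+\sum_\tau U_\tau\chi^2\Big). \tag{30}
$$

Here $\nabla_iS=\mathbf q(x_i)$, where $\mathbf q=J*[\Lambda''(\rho)\nabla\rho]$. From $|\nabla\rho|\le\rho/R$ one has $|\mathbf q|\le1/(2R)$ and $|\nabla\mathbf q|\le1/(2R^2)$. For each configuration the three terms in Eq. (30) satisfy

$$
\begin{aligned}
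\sum_i\Delta_iS&=\int\Lambda'(\rho)\Delta\rho+\int\Lambda''(\rho)\sum_i|\nabla J(x-x_i)|^2\le-2\int|\nabla\psi|^2+\frac C{R^5}\,{\rm vol}\{\rho>\rho_-\},\\
\sum_i|\nabla_iS|^2&\le\int\rho\,\Lambda''(\rho)^2|\nabla\rho|^2=\int|\nabla\psi|^2,\\
\sum_i\nabla_i\ln F\cdot\nabla_iS&=\sum_{i<j}\mathbf b_{ij}\cdot[\mathbf q(x_i)-\mathbf q(x_j)]\le\frac{CP}{R^2}.
\end{aligned}\tag{31}
$$

The first line uses $|\nabla J|^2\le CJ/R^5$, and the second is Jensen's inequality. Since $R^{-5}=\lambda^{3.05}$ and $R^{-2}=\lambda^{1.22}$, Eqs. (22) and (27) control both errors, and

$$
Q\ge Q_S+\Big\langle\int|\nabla\psi|^2\Big\rangle-o(1)(\mathcal A+Q+Z). \tag{32}
$$

This resembles the Hoffmann-Ostenhof inequality [19]. It refers, however, to the measured density instead of the averaged one, and it leaves $Q_S$ available for the collisions.

Since $U\ge0$, the triples which do not lie inside a single cube of side $\ell$ can be dropped from $Q_S$, as in the cell method of Lieb and Yngvason [9]. When the particles of a cube which is not $n_2$-crowded move within it, $S$ changes by at most $n_2\ell/R=o(1)$. Equation (28) therefore applies, and the cube contributes at least $[1-o(1)](g_3/6)\int_B\sigma^3$.

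To include the crowded cubes, let $p(\sigma)$ equal $\sigma^3$ up to $\rho_+$ and follow its tangent beyond that point. This function is convex, and $p(\sigma)\le\min(\sigma^3,3\rho_+^2\sigma)$. By Eq. (19) the crowded cubes contribute at most $C\rho_+^2\ell^6n_2^{-2}Q\le C\varepsilon^2Q$ to $\langle\int p(\sigma)\rangle$. By Eq. (21) and Jensen's inequality, $\int u^6\le[1+o(1)]\int p(\sigma)$. Hence $Q_S\ge[1-o(1)](g_3/6)\langle\int u^6\rangle-C\varepsilon^2Q$. With $|\nabla u|\le|\nabla\psi|$ and Eq. (22), Eq. (32) becomes

$$
(1+C\varepsilon)Q\ge\mathcal K-\varepsilon\mathcal A-Z. \tag{33}
$$

The energy of $\Psi$ is $Q-\lambda\langle\sum v_{ij}\rangle$. Combining Eqs. (24) and (33) one arrives at

$$
\langle\Psi|H_\lambda|\Psi\rangle\ge(1-C\varepsilon)\mathcal K-(1+C\varepsilon)\mathcal A-C\varepsilon\lambda^2N. \tag{34}
$$

The first two terms equal $(1-2C\varepsilon)(\mathcal K-\mathcal A)+C\varepsilon(\mathcal K-3\mathcal A)$, and Eq. (2), with $3g_2$ in place of $g_2$, gives $\mathcal K-3\mathcal A\ge9\mu_0N$. Since $|\mu_0|$ is of order $\lambda^2$,

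$$
\langle\Psi|H_\lambda|\Psi\rangle\ge(1-2C\varepsilon)\langle\mathcal E[u]\rangle-C'\varepsilon|\mu_0|N. \tag{35}
$$

In every configuration $\mathcal E[u]\ge E_{\rm MF}(N)$, and $E_{\rm MF}(N)\le0$. This proves the lower bound in Eq. (9).

If $N\le N_c$, then $\lambda^2N\le C$ and $Z\le C\varepsilon Q$. In this case $Z$ can be absorbed into the terms $C\varepsilon Q$ of Eqs. (24) and (33), and Eq. (34) holds without its last term. What remains is a positive multiple of the functional (1) with $g_2$ multiplied by $1+O(\varepsilon)$. By Eq. (3) it is nonnegative for $N\le(1-C\varepsilon)N_c$. This proves the first half of Eq. (10).

For the upper bound it suffices to treat $N>N_c$, since $E(N)\le0$. I use a product of two- and three-body correlation factors, estimated as in Refs. [11]. Choose $\phi\ge0$ with $\int\phi^2=N$, $\mathcal E[\phi]\le E_{\rm MF}(N)+\varepsilon\lambda^2N$ and $\phi^2\le C\lambda$. The last condition is harmless. Cutting $\phi^2$ off at $2|g_2|/g_3$ does not raise $\mathcal E$, and the lost norm can be restored by a distant, arbitrarily flat bump. Each term of $\mathcal E[\phi]$ is then at most $C\lambda^2N$ in magnitude.

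Choose also a Lipschitz function $h$ which attains the infimum (8) within $\varepsilon$. By truncation, by averaging over permutations, and by admixing a small constant, one can take it symmetric and such that $0<h\le1$. Let $r_h\ge1$ be a diameter beyond which $h=1$. The trial state is

$$
\Psi\propto F\,\Theta\prod_i\phi(x_i),\qquad\Theta=\prod_\tau h_\tau .
$$

Let $I_n$ be the integral of $(F\Theta)^2\prod_i[\phi^2(x_i)/N]$ for $n\le N$ particles. No correlation factor exceeds 1, and all the factors of a particle equal 1 if it has no neighbor within $r_h$. Hence $(1-Cr_h^3\lambda)I_n\le I_{n+1}\le I_n$. Dropping the factors which connect $k\le5$ given particles to the rest, one finds for their joint probability density

$$
\Pi_k\le[1+o(1)]\,(F_k\Theta_k)^2\prod_{i\le k}\frac{\phi^2(x_i)}N,\qquad\Pi_2\ge[1-o(1)]\,f_{12}^2\,\frac{\phi^2(x_1)\phi^2(x_2)}{N^2}, \tag{36}
$$

where $F_k\Theta_k$ contains only the factors among these $k$ particles. The second bound follows from $I_N\le I_{N-2}$ and from the first bound for $N-2$ particles. The latter shows that the probability of finding one of them within $r_h$ of $x_1$ or $x_2$ is $o(1)$.

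Now evaluate Eq. (7). If $\mathbf 1_i$ indicates that particle $i$ has a neighbor within $r_h$, then

$$
|\nabla\ln\phi(x_i)+\nabla_i\ln\Theta|^2\le(1+\mathbf 1_i/\varepsilon)\,|\nabla\ln\phi(x_i)|^2+(1+\varepsilon)\Big|\sum_{\tau\ni i}\nabla_i\ln h_\tau\Big|^2 .
$$

By Eq. (36) the first term contributes at most $[1+o(1)]\int|\nabla\phi|^2$. The diagonal part of the second term combines with $\sum U_\tau$ into the integrand of Eq. (8). Since $\int\phi^2(x)\phi^2(x+y)\phi^2(x+y')\,d^3x\le\int\phi^6$, it contributes at most $(1+C\varepsilon)(g_3/6)\int\phi^6$. The off-diagonal part requires four or five particles within a distance $2r_h$, and it is $O(\lambda^3N)$ at fixed $\varepsilon$.

For the attraction note that, if $|y|\le1$,

$$
\int\phi^2(x)\phi^2(x+y)\,d^3x=\int\phi^4-\frac12\int[\phi^2(x+y)-\phi^2(x)]^2d^3x\ \ge\ \int\phi^4-C\lambda\int|\nabla\phi|^2 .
$$

Because $N>N_c\to\infty$, the bound on $\Pi_2$ gives $\lambda\langle\sum v_{ij}\rangle\ge\frac12|g_2|\int\phi^4-o(1)\lambda^2N$. Altogether $E(N)\le E_{\rm MF}(N)+C\varepsilon\lambda^2N$, which completes the proof of Eq. (9). The second half of Eq. (10) follows, since for $N\ge(1+\kappa)N_c$ the ratio $E_{\rm MF}(N)/N|\mu_0|$ lies below a negative constant depending only on $\kappa$.

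The density is determined by the same estimates. For states of energy $E(N)+o(N|\mu_0|)$, let $\varepsilon$ tend to zero sufficiently slowly with $\lambda$. Equations (9) and (35) show that the nonnegative quantity $\mathcal E[u]-E_{\rm MF}(N)$ has mean $o(N|\mu_0|)$.

Suppose that $N/N_c\to\gamma\in(1,\infty)$, and use the rescaled variables of Ref. [5]. Outside a set of configurations of vanishing probability, $\mathcal E[u]$ tends to the minimum at the norm $\gamma N_c$. The norm of $u$ must tend to this value as well, because $E_{\rm MF}$ is continuous and strictly decreasing above $N_c$. By the compactness of minimizing sequences, the $L^2$ distance from $u$ to the set of minimizers tends to zero. Since $u^2\le\rho$ and $\int\rho=N$, one also has $\int|\rho-u^2|=o(N)$. On the exceptional configurations the integral in Eq. (12) is still $O(N)$, and Eq. (12) follows.

If instead $N/N_c\to\infty$, use Eq. (2) in the form

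$$
\mathcal E[u]-\mu_0N=\int|\nabla u|^2+|\mu_0|\int\left[u^2\Big(\frac{u^2}{\rho_0}-1\Big)^2+(\rho-u^2)\right]. \tag{37}
$$

The left side has mean $o(N|\mu_0|)$. Wherever $|\rho-\rho_0|>\kappa\rho_0$, either $|u^2-\rho_0|>\kappa\rho_0/2$, or else $u^2\le(1+\kappa/2)\rho_0$ and $\rho-u^2\ge\kappa\rho_0/2$. In both cases $\rho$ is bounded by a $\kappa$-dependent multiple of the square bracket. This proves Eq. (13).

Since $E(N)$ is nonincreasing in $\lambda$, Eq. (10) also fixes the scattering length at which $N$ bosons first bind,

$$
a_-(N)=-\frac{M_c^{1/2}D^{1/4}}{8\pi\sqrt N}\,[1+o(1)],\qquad N\to\infty. \tag{38}
$$

For the present class of forces this establishes the power law predicted in Ref. [6], together with its coefficient.

Some assumption of the kind made in Eq. (6) is unavoidable. If any cluster is already bound at $a=0$, subadditivity gives a binding energy per particle which does not vanish with $a$, and Eq. (9) is false. Equation (6) is a sufficient condition, and it calls for a true three-body force. The proof therefore covers neither the purely pairwise van der Waals forces of Refs. [6,8] nor the Efimov regime and the fermionic droplets of Ref. [3]. It gives no explicit rate in Eq. (9), and it resolves the surface energy only if $a\to0$ is taken before $N/N_c\to\infty$.

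Lastly, Eq. (10) bears on the lifetime of these objects. For the Hamiltonian (4) no cluster of fewer than $(1-\kappa)N_c$ particles is bound. There are thus no dimers, trimers or other small molecules into which the liquid could recombine.

---

[1] M. Schmitt *et al.*, Nature **539**, 259 (2016); C. R. Cabrera *et al.*, Science **359**, 301 (2018); G. Semeghini *et al.*, Phys. Rev. Lett. **120**, 235301 (2018).

[2] D. S. Petrov, Phys. Rev. Lett. **115**, 155302 (2015).

[3] A. Bulgac, Phys. Rev. Lett. **89**, 050402 (2002), cond-mat/9902131. For trapped gases with a three-body term see also A. Gammal *et al.*, J. Phys. B **33**, 4053 (2000).

[4] L. Jeanjean and S.-S. Lu, *On global minimizers for a mass constrained problem*, arXiv:2108.04142, Theorem 1.1, Remarks 1.2(i) and 1.3(ii), and Lemma 2.2. See also R. Killip, T. Oh, O. Pocovnicu and M. Vişan, Arch. Ration. Mech. Anal. **225**, 469 (2017).

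[5] Measure densities in units of $8\pi|a|/D$ and lengths in units of $\sqrt D/(8\pi|a|)$. Then $\mathcal E$ becomes a multiple of $\int(|\nabla\phi|^2-\phi^4/2+\phi^6/3)$, and $M_c$ is the largest value of $\int\phi^2$ at which this functional is nonnegative for all $\phi$. An equivalent rescaling appears in Ref. [3].

[6] W. Zwerger, J. Stat. Mech. (2019) 103104, arXiv:1906.01273.

[7] S. Tan, Phys. Rev. A **78**, 013636 (2008).

[8] P. M. A. Mestrom *et al.*, Phys. Rev. Lett. **124**, 143401 (2020), arXiv:1912.10812; D. T. Son, M. Stephanov and H.-U. Yee, arXiv:2006.01156.

[9] F. J. Dyson, Phys. Rev. **106**, 20 (1957); E. H. Lieb and J. Yngvason, Phys. Rev. Lett. **80**, 2504 (1998). Division by a fixed one-body profile before using cells is due to E. H. Lieb, R. Seiringer and J. Yngvason, Phys. Rev. A **61**, 043602 (2000).

[10] P. T. Nam, J. Ricaud and A. Triay, arXiv:2110.08195; J. Math. Phys. **63**, 071903 (2022); and the review arXiv:2202.13967. Equation (29) plays the role of their three-body Dyson lemma.

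[11] F. L. A. Visconti, arXiv:2402.05646. The estimate of three-body correlation factors used there is due to L. Junge and F. L. A. Visconti, *Ground state energy of a dilute Bose gas with three-body hard-core interactions* (2024).

[12] J. O. Lee, arXiv:0803.0533; J. Yin, arXiv:0808.4066.

[13] R. Seiringer, J. Spectr. Theory **2**, 321 (2012).

[14] D.-T. Nguyen and J. Ricaud, arXiv:2306.17617; D.-T. Nguyen, arXiv:2608.29874 and arXiv:2608.29875.

[15] A. Triay and F. L. A. Visconti, *Stability of attractive 3D Bose gases with repulsive three-body interactions*, arXiv:2610.37565.

[16] F. Calogero and C. Marchioro, J. Math. Phys. **14**, 182 (1973).

[17] The Euler equation of (8) states that $f_{12}f_{13}f_{23}h$ is the zero-energy three-body wave function. Its flux at infinity corresponds to $h\simeq1-\sqrt3\,g_3/[4\pi^3(r_{12}^2+r_{13}^2+r_{23}^2)^2]$, which is the definition of Ref. [7] with $g_3=\hbar^2D/m$. Only the variational definition is used in the proofs.

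[18] See E. H. Lieb and M. Loss, *Analysis*, 2nd ed. (AMS, Providence, 2001), for the Poincaré and Sobolev inequalities. Reflection in the faces of $B$ and a smooth cutoff turn the usual Hardy inequality into $\int_B\eta^2/|x-y|^2\le C\int_B(|\nabla\eta|^2+\eta^2/s^2)$. Applying this to $x_1$, and then the Poincaré inequality on $B^n$, gives the form in Eq. (14).
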